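\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\va}{\varepsilon}
\newcommand{\lda}{\lambda}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{\bf\Large Failure of Fowler's classification for fractional Laplacian equations on the line and near an isolated singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract}
A bounded solution of $-v''=f(v)$ is monotone, a single bump, or periodic. Cabr\'e asked whether the same is true of $(-\Delta)^\sigma v=f(v)$ in $\R$. We show that the answer is negative for every $\sigma\in(0,1)$. After a uniformly small change of $f$, and stably under further small changes, there are solutions whose tall and short crests follow any prescribed sequence. For $\sigma<1/2$ this already happens for positive solutions of $(-\Delta)^\sigma v+v=v^p$, for an interval of exponents that is subcritical when $\sigma<1/6$. It also happens at isolated singularities of the critical fractional H\'enon equation. In contrast, small oscillations about a nondegenerate center are always periodic.

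\section{Introduction}
Let $n\ge3$ and $\alpha>-2$. For radial functions, the critical equation
\be\label{I1}
-\Delta u=|x|^\alpha u^{\frac{n+2+2\alpha}{n-2}},\quad u>0\quad\mbox{in }\ \R^n\setminus\{0\},
\ee
is transformed by $u=|x|^{-\frac{n-2}{2}}v(-\log|x|)$ into an equation of the form $-v''=f(v)$. The phase plane shows, for any $f\in C^1$, that
\be\label{I2}
\mbox{\it every bounded solution is monotone, a single bump, or periodic.}
\ee
Here a single bump has one extremum and the same limit at both ends. This is the basis of Fowler's description \cite{Fow} of the singular radial solutions of \eqref{I1}. For $\alpha=0$, Caffarelli-Gidas-Spruck \cite{CGS} proved that every non-removable isolated singularity is asymptotic to one of Fowler's solutions.

Now let $0<\sigma<1$, and let $(-\Delta)^\sigma$ be the operator with symbol $|\xi|^{2\sigma}$. The counterpart of \eqref{I1} is
\be\label{I3}
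(-\Delta)^\sigma u=|x|^\alpha u^{\frac{n+2\sigma+2\alpha}{n-2\sigma}},\quad u>0\quad\mbox{in }\ \R^n\setminus\{0\}.
\ee
For $\alpha=0$, Caffarelli-Jin-Sire-Xiong \cite{CJSX} showed that singular solutions are radial and satisfy
\be\label{I4}
c_1|x|^{-\frac{n-2\sigma}{2}}\le u(x)\le c_2|x|^{-\frac{n-2\sigma}{2}}.
\ee
Li-Bao \cite{LB} obtained the corresponding results for a critical system of two equations, whose second order version was studied by Chen-Lin \cite{CL}. These theorems reduce the problem to bounded solutions of an autonomous nonlocal equation in one variable. To go further one needs a substitute for \eqref{I2}.

For systems, \eqref{I2} cannot be expected even when $\sigma=1$; see the quasiperiodic solutions of Chen-Wei-Yang \cite{CWY}. For the single equation \eqref{I3} with $\alpha=0$ it does hold. Periodic solutions were constructed in \cite{DPGW}. The classification was proved by Andrade et al.\ \cite{ADORW} for $\sigma$ near $1$, and by Jin-Liao-Xiong \cite{JLX} and Bogo \cite{Bo} for $\sigma=1/2$. An extension to all $\sigma\in(0,1)$ is reported in \cite{JLX}.

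Whether a general principle lies behind these results is a question already for the model equation
\be\label{I5}
(-\Delta)^\sigma v=f(v)\quad\mbox{in }\ \R.
\ee
Cabr\'e \cite{Ca} asks whether \eqref{I2} holds for \eqref{I5}. There is good evidence in its favor. When $\sigma=1/2$, it was proved by Amick-Toland \cite{AT} for $f=v^2-v$ and by Toland \cite{To} for $f=\sin v$. For all $\sigma$, the equation has a first integral (Cabr\'e-Sire \cite{CS}), and ground states are unique for $f=v^p-v$ with $p$ subcritical (Frank-Lenzmann \cite{FL}).

We prove that \eqref{I2} fails for every $\sigma\in(0,1)$, in the following strong sense.

\begin{defn}\label{def}
A uniformly bounded family of continuous functions $v_S$ on $\R$, indexed by all subsets $S\subset\Z$, is \emph{chaotic} if there are $d>0$ and $b_1<b_2<b_3<b_4$ with the following property. For each $S$ there are points $x_j$, $j\in\Z$, with $|x_{j+1}-x_j-d|\le d/10$, such that, with $W_j=[x_j-d/5,x_j+d/5]$,
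\begin{description}
\item[(a)] $v_S\le b_1$ outside $\bigcup_jW_j$, and $v_S(x_j)\ge b_2$ for all $j$;
\item[(b)] $v_S\le b_3$ on $W_j$ if $j\notin S$, and $v_S(x_j)\ge b_4$ if $j\in S$.
\end{description}
\end{defn}

Thus $v_S$ oscillates forever, and its $j$-th crest is tall exactly when $j\in S$. Suppose that
\[
|v_{S'}(x+P)-v_S(x)|<\min\{b_2-b_1,\,b_4-b_3\}\quad\mbox{for all large }x.
\]
By (a), translation by $P$ matches the crests far to the right one to one and in order. By (b), it preserves their types. Hence, unless $S\cap\mathbb N$ is eventually periodic, $v_S$ is not asymptotic at $+\infty$ to any periodic function. It also follows that a chaotic family contains a continuum of functions no two of which are translates of each other.

\begin{thm}\label{thm1}
Let $0<\sigma<1$, $f\in C^1(\R)$ and $\va>0$. Assume either that $f(v_0)=0<f'(v_0)$ for some $v_0$, or that \eqref{I5} has a nonconstant bounded solution. Then there are $\tilde f\in C^1(\R)$ with $|\tilde f-f|\le\va$, a compact interval $J$ and $\delta>0$ such that $(-\Delta)^\sigma v=g(v)$ has a chaotic family of solutions for every $g\in C^1(\R)$ with $|g-\tilde f|\le\delta$ on $J$.

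Under the first assumption, $\tilde f-f$ can be chosen smooth, nondecreasing and arbitrarily small in any given H\"older norm of exponent less than $1$, and the solutions satisfy $|v_S-v_0|\le\va$.
\end{thm}

In particular $g$ can be a polynomial. The theorems of Amick-Toland and Toland do not survive uniformly small changes of the nonlinearity. The proof also gives a counterexample of Allen-Cahn type, with $\tilde f$ odd, having only the zeros $-1,0,1$, and equal to $v-v^3$ outside a small neighborhood of $0$.

When $\sigma<1/2$, no perturbation is needed. Let
\[
p_*:=\frac{1+2\sigma}{1-2\sigma}
\]
be the critical exponent in dimension one.

\begin{thm}\label{thm2}
Let $0<\sigma<1/2$. There is $\va>0$ such that
\be\label{I6}
(-\Delta)^\sigma v+v=v^p\quad\mbox{in }\ \R
\ee
has a chaotic family of smooth solutions with $v_S\ge1/2$, provided that
\[
\sigma<\tfrac16\ \mbox{ and }\ p_*-\va<p<p_*,\qquad\mbox{or}\qquad \sigma\ge\tfrac16\ \mbox{ and }\ p_*<p<p_*+\va.
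\]
\end{thm}

The first alternative lies within the range of the uniqueness theorem of \cite{FL}. Both theorems have counterparts for isolated singularities.

\begin{thm}\label{thm3}
Let $n\ge2$. Each of the following equations has smooth positive radial solutions $u_S=|x|^{-\frac{n-2\sigma}{2}}v_S(-\log|x|)$ in $\R^n\setminus\{0\}$ which satisfy \eqref{I4} and for which $\{v_S\}$ is chaotic.
\begin{description}
\item[(i)] The equation
\[
(-\Delta)^\sigma u=k\big(|x|^{\frac{n-2\sigma}{2}}u\big)\,u^{\frac{n+2\sigma}{n-2\sigma}},
\]
where $\sigma\in(0,1)$ and $\va>0$ are arbitrary and $k:\R\to[1,1+\va]$ is a suitable smooth nondecreasing function.
\item[(ii)] Equation \eqref{I3}, where $0<\sigma<1/2$ and $\alpha-\frac{2\sigma(n-1)}{1-2\sigma}$ is positive and sufficiently small.
\end{description}
\end{thm}

So, for a single fractional equation, scale invariance, radial symmetry and the bounds \eqref{I4} do not force asymptotic periodicity in $\log|x|$. Our last result gives a part of \eqref{I2} that remains true. It shows that the last assertion of Theorem \ref{thm1} fails if the H\"older norm is replaced by the $C^1$ norm.

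\begin{thm}\label{thm4}
For each $\sigma\in(0,1)$ there is $\delta>0$ with the following property. Let $f\in C^1(\R)$, $f(v_0)=0$, and $|f'-\Lambda|\le\delta\Lambda$ on an interval $J\ni v_0$ for some $\Lambda>0$. Then every bounded solution of \eqref{I5} with values in $J$ is periodic (possibly constant) and even about some point.
\end{thm}

We do not decide whether \eqref{I2} holds for $f=v-v^3$ itself, or for \eqref{I6} outside the ranges of Theorem \ref{thm2} and \cite{AT}.

All the proofs rewrite the equation near a center as a harmonic oscillator coupled to a positive kernel $M$, which is absent when $\sigma=1$. Through $M$, a source placed on a crest raises that crest to first order in its mass. By the first integral, it changes the amplitude of the oscillator only to higher order. Each crest can therefore sustain a source or not, whatever the other crests do. The source comes from a small step in $f$ in Theorem \ref{thm1}, and from a bubble in Theorem \ref{thm2}.

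Several ingredients have antecedents. Splittings into a sinusoid and a completely monotone remainder appear in Kwa\'snicki \cite{Kw}, and expansions of the Green function on the cylinder appear in Ao et al.\ \cite{Ao}. Our first integral is a version of those in \cite{CS,DG}. Bumps sustained by a step nonlinearity go back to Amari \cite{Am}. The treatment of each bubble is a finite dimensional reduction of the usual kind, as in \cite{BLR}.

Section \ref{S2} contains the reformulation and the first integral. Theorems \ref{thm1} and \ref{thm3}(i) are proved in Section \ref{S3}, Theorems \ref{thm2} and \ref{thm3}(ii) in Section \ref{S4}, and Theorem \ref{thm4} in Section \ref{S5}. The properties of $M$ are verified in Section \ref{S6}.

\section{Preliminaries}\label{S2}
\subsection{The Emden-Fowler Variables}
We treat two symbols together. With $m=\frac{n-2\sigma}{2}$, they are
\[
{\rm(L)}\quad\Theta(\xi)=1+|\xi|^{2\sigma},\qquad\qquad
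{\rm(C)}\quad\Theta(\xi)=\frac{2^{2\sigma}}{\theta_0}\left|\frac{\Gamma(\frac{m+2\sigma+i\xi}{2})}{\Gamma(\frac{m+i\xi}{2})}\right|^2,
\]
where $\theta_0>0$ is chosen so that $\Theta(0)=1$. In case (C), the product formula for $\Gamma$ gives
\be\label{prod}
\Theta(\xi)=\prod_{j\ge0}\frac{1+\xi^2/(m+2j)^2}{1+\xi^2/(m+2\sigma+2j)^2},
\ee
and by \cite{DG,DPGW},
\be\label{EF}
(-\Delta)^\sigma\big(|x|^{-m}v(-\log|x|)\big)=\theta_0|x|^{-m-2\sigma}\,(\Theta(D)v)(-\log|x|).
\ee
Hence \eqref{I6}, and \eqref{I3} for $u=\theta_0^{1/(p-1)}|x|^{-m}v(-\log|x|)$ with $p=\frac{n+2\sigma+2\alpha}{n-2\sigma}$, both take the form $\Theta(D)v=v^p$. In both cases $\Theta(D)v-v={\rm p.v.}\int(v(\cdot)-v(\cdot+y))J_\sigma(y)dy$, with an even kernel satisfying $0<J_\sigma(y)\le C|y|^{-1-2\sigma}$; see \cite{DPGW} for (C).

Given $p>1$, define $\xi_0>0$ by $\Theta(\xi_0)=p$, and put
\[
\ell(\xi):=\Theta(\xi_0\xi)-p,\qquad\LL:=\ell(D).
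\]
In case (L), $\ell=(p-1)(|\xi|^{2\sigma}-1)$. The substitution $v(x)=1+w(\xi_0x)$ turns $\Theta(D)v=v^p$ into
\be\label{power}
\LL w=(1+w)^p-1-pw.
\ee
By Stirling's formula, there is $c_p>0$ such that
\be\label{stir}
\ell(\xi)=c_p|\xi|^{2\sigma}+e_0-p+O(|\xi|^{2\sigma-2})\quad\mbox{as }|\xi|\to\infty,
\ee
where $e_0=1$ in case (L) and $e_0=0$ in case (C). This expansion may be differentiated.

We shall construct bounded Lipschitz distributional solutions. By the Schauder estimates for $(-\Delta)^\sigma$ \cite[Propositions 2.8, 2.9]{Si}, they are classical, and smooth when the nonlinearity is smooth.

\subsection{An Oscillator and a Positive Kernel}
\begin{lem}\label{kernel}
There are $\kappa>0$ and a nonzero positive measure $\varrho$ on $(0,\infty)$ such that $M(x):=\int e^{-t|x|}\varrho(dt)$ belongs to $L^1(\R)$ and
\be\label{split}
\frac1{\ell(\xi)}=\frac{\kappa}{\xi^2-1}+\widehat M(\xi).
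\ee
Moreover:
\begin{description}
\item[(i)] In case {\rm(L)}, and in case {\rm(C)} with $p=\frac{n+2\sigma}{n-2\sigma}$,
\[
\Sigma:=\sum_{j\ne0}M(2\pi j)\le\tfrac18M(0),\qquad\mbox{where }M(0)\in(0,\infty].
\]
\item[(ii)] Let $\sigma<1/2$ and $a:=\frac12-\sigma$. Let $R(x)={\rm const}\cdot|x|^{-2a}$ be the kernel with $\widehat R=|\xi|^{-2\sigma}$, and put $M_\lda(x):=c_p\lda^{2a}M(\lda x)$. Then $M_\lda\le C|x|^{-2a}$, $M_\lda\to R$ in $L^1_{\rm loc}$ as $\lda\to0$, and
\be\label{xM}
\big|xM'+2aM-2\sigma(p-e_0)M*M\big|\le C\quad\mbox{a.e.\ in }\R.
\ee
\end{description}
The bounds on $\kappa$ and $\|M\|_{L^1}$ and the statements in {\rm(ii)} are locally uniform in $p>1$.
\end{lem}

The proof is in Section \ref{S6}. Note that $M$, $|M'|$ and $M''$ decrease on $(0,\infty)$, and that $\int(|xM'|+x^2M'')=3\|M\|_{L^1}$.

\begin{lem}\label{equiv}
Let $w,h$ be bounded and $z:=w-M*h$. Then $\LL w=h$ if and only if $z''+z=-\kappa h$.
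\end{lem}
\begin{proof}
The operators $\LL$ and $M*$ act continuously on $\mathcal W:=\bigcap_kW^{k,1}(\R)$, in which $C_c^\infty$ is dense. Consider pairs $\varphi,\eta\in\mathcal W$ with
\[
\LL\varphi=-\eta''-\eta=:\Psi,\qquad\varphi=\kappa\eta+M*\Psi.
\]
By \eqref{split}, either member of such a pair can be prescribed arbitrarily. For every pair,
\[
\int(w\,\LL\varphi-h\varphi)=\int\big(z(-\eta''-\eta)-\kappa h\eta\big).\qedhere
\]
\end{proof}

In the constructions we first cut off the forcing of the oscillator. Given $h\in L^\infty$ and a Lipschitz function $\chi$ with values in $[0,1]$, we solve
\be\label{osc}
\zeta'=i\zeta+i\kappa\chi(|\zeta|)h,\qquad z:=\re\zeta.
\ee
Then $\zeta=z-iz'$ and $z''+z=-\kappa\chi(|\zeta|)h$. In polar form $\zeta=\rho e^{i\theta}$,
\be\label{polar}
\rho'=\kappa\chi(\rho)h\sin\theta,\qquad\theta'=1+\kappa\rho^{-1}\chi(\rho)h\cos\theta.
\ee

\subsection{A First Integral}
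For bounded $h_1,h_2$ define
\[
B[h_1,h_2](t):=\iint_{y<t<x}M'(x-y)h_1(x)h_2(y)\,dx\,dy.
\]
Integrating in $x$ first, we get
\be\label{Bbound}
|B[h_1,h_2](t)|\le\|h_1\|_\infty\,(M*|h_2|)(t).
\ee
The same bound holds with the roles of $h_1$ and $h_2$ exchanged.

\begin{lem}\label{energy}
Let $N$ be locally Lipschitz and $\NN(w):=\int_0^wN$. Let $g$ be bounded and Lipschitz. Suppose that $w$ and $\zeta$ are bounded, that $h=N(w)+g$, that \eqref{osc} holds, and that $w=z+M*h$ in $\R$. Then $w$ is Lipschitz, and
\[
H:=\frac{|\zeta|^2}{2\kappa}+\NN(w)+B[h,h]
\]
satisfies $H'=-gw'$ on every interval where $\chi(|\zeta|)=1$.
\end{lem}
\begin{proof}
The truncation $M^k:=\min\{M,k\}$ lies in $W^{1,1}$, so $M^k*h$ is Lipschitz. Choose $k$ so large that $\|M-M^k\|_{L^1}$ times the Lipschitz constant of $N$ on the range of $w$ is at most $1/2$. Then
\[
\|w(\cdot+t)-w\|_\infty\le C|t|+\tfrac12\|w(\cdot+t)-w\|_\infty,
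\]
so $w$ and $h$ are Lipschitz.

With $M^k$ in place of $M$, direct differentiation gives $B[h,h]'=-h\,(M^k*h')$. Letting $k\to\infty$, we obtain $B[h,h]'=-h\,(M*h')=-h(w'-z')$. Finally, $(|\zeta|^2)'=-2\kappa hz'$ wherever $\chi=1$.
\end{proof}

\section{Chaotic Solutions near a Center}\label{S3}
\subsection{Proof of Theorems \ref{thm1} and \ref{thm3}(i)}
In this section $\LL$ is one of the operators in Lemma \ref{kernel}(i). For small $r>0$ put
\[
\beta:=r^2\Big/\int_0^{2r}M,\qquad\mbox{so that}\qquad r^3\le\beta\le Cr.
\]
Let $\Phi$ be a smooth nondecreasing function with
\[
\Phi=0\ \mbox{ on }(-\infty,1+\tfrac{3}{10}r^2],\qquad\Phi=\beta\ \mbox{ on }[1+\tfrac{4}{10}r^2,\infty).
\]

\begin{prop}\label{step}
Let $r$ be sufficiently small, and let $N$ be Lipschitz with $|N-\Phi|\le r^3$ on $[-2,2]$. Then $\LL w=N(w)$ has a chaotic family of solutions with $-1-r^2/4\le w_S\le2$.
\end{prop}

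We first deduce the theorems. Fix such an $r$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $f(v_0)=0<f'(v_0)=:\Lambda$. For $A>0$ set
\[
\tilde f(v):=f(v)+\Lambda A\,\Phi\Big(\frac{v-v_0}{A}\Big),\qquad v(x)=v_0+Aw\big(\Lambda^{1/2\sigma}x\big).
\]
Then $(-\Delta)^\sigma v=g(v)$ becomes $\LL w=N(w)$, in case (L) with $p=2$, where
\[
N(w)=(\Lambda A)^{-1}g(v_0+Aw)-w.
\]
For $g=\tilde f$ we have $N\to\Phi$ uniformly on $[-2,2]$ as $A\to0$. So for small $A$, Proposition \ref{step} applies with $J=[v_0-2A,v_0+2A]$ and $\delta=\Lambda Ar^3/2$. The $C^\gamma$ norm of $\tilde f-f$ is $O(A^{1-\gamma})$.

Next suppose that \eqref{I5} has a nonconstant bounded solution $v$. Suitable translates of $v$ converge to a solution that attains the value $\sup v$, whence $f(\sup v)\ge0$. Likewise $f(\inf v)\le0$. A uniformly small change of $f$ makes both inequalities strict. By Sard's theorem, adding a small constant then makes $0$ a regular value. The new function has a zero with positive derivative, and the first case applies.
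\end{proof}

For $f=v-v^3$ and $v_0=0$, we may replace $\Phi(w)$ by $\Phi(w)-\Phi(-w)$, multiplied by an even cutoff equal to $1$ on $[-2,2]$. This changes nothing on the range of $w_S$, and gives the Allen-Cahn type example of the introduction.

\begin{proof}[Proof of Theorem \ref{thm3}(i)]
Take case (C) with $p=\frac{n+2\sigma}{n-2\sigma}$, and let $c=\theta_0^{1/(p-1)}$. Define $k$ by $k(cv):=1+A\Phi((v-1)/A)$, and put $u=c|x|^{-m}\big(1+Aw(-\xi_0\log|x|)\big)$. By \eqref{EF} the equation becomes
\[
\LL w=A^{-1}\big((1+Aw)^p-1-pAw\big)+(1+Aw)^p\Phi(w).
\]
As $A\to0$, the right side tends to $\Phi(w)$ uniformly on $[-2,2]$. So Proposition \ref{step} applies.
\end{proof}

\subsection{Proof of Proposition \ref{step}}
We may assume that $|N-\Phi|\le r^3$ on all of $\R$. Fix $S\subset\Z$. Below, $O$ and $o$ refer to $r\to0$ and are uniform in $S$ and $N$.

\medskip\noindent\emph{Step 1. A modified problem.}
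Choose $\chi$ with $\chi(\rho)=1$ for $|\rho-1|\le r^{5/2}$ and $\chi(\rho)=0$ for $|\rho-1|\ge2r^{5/2}$. Given $h$ with $\|h\|_\infty\le2\beta$, solve \eqref{osc} with $\zeta(0)=1$ and $\theta(0)=0$. By \eqref{polar},
\be\label{rt}
|\rho-1|\le2r^{5/2},\qquad\theta'=1+O(r).
\ee
Put $w:=z+M*h$ and $E_k:=\{x:{\rm dist}(\theta(x),2\pi S)\le kr\}$ for $k=1,2$. Define
\[
\mathcal Th:=N(w)-\Phi(w)+\beta\mathbf 1_{E_1}+\Phi(w)\mathbf 1_{E_2\setminus E_1}.
\]
Then $\|\mathcal Th\|_\infty\le2\beta$.

The ball $\{\|h\|_\infty\le2\beta\}$ is compact and metrizable in the weak-$*$ topology. If a sequence in it converges weakly-$*$, the corresponding functions $\zeta$ and $\theta$ converge locally uniformly, by the Arzel\`a-Ascoli theorem and uniqueness for \eqref{osc}. Hence the functions $w$ converge pointwise, and the indicator functions converge almost everywhere. So $\mathcal T$ is continuous, and by the Schauder-Tychonoff theorem it has a fixed point $h$. This fixed point satisfies
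\be\label{hbd}
\beta\mathbf 1_{E_1}-r^3\le h\le\beta\mathbf 1_{E_2}+r^3.
\ee

\medskip\noindent\emph{Step 2. The fixed point satisfies $h=N(w)$.}
For an interval $I$, the value $(M*\mathbf 1_I)(x)$ lies between $\int_0^{|I|}M$ and $2\int_0^{|I|}M$ if $x\in I$, and is at most $\int_0^{|I|}M$ if $x\notin I$. The components of $E_k$ have length $2kr(1+o(1))$, and $t\mapsto\int_0^tM$ is concave. It follows from \eqref{hbd} that
\be\label{Mh}
M*|h|=O(r^2),
\ee
and that on $E_1$
\[
w\ge\cos r+r^2-o(r^2)=1+\big(\tfrac12-o(1)\big)r^2.
\]
Hence $\Phi(w)=\beta$ on $E_1$.

Now let $x\notin E_2$, and choose $j$ with $\vartheta:=|\theta(x)-2\pi j|\le\pi$. If $\vartheta\ge\sqrt r$, then $w(x)<1$ by \eqref{rt} and \eqref{Mh}. If $\vartheta<\sqrt r$, the components of $E_2$ with index different from $j$ contribute to $\beta(M*\mathbf 1_{E_2})(x)$ at most
\[
4r\beta\,(\Sigma+o(1))=2r^2\Big(\frac{\Sigma}{M(0)}+o(1)\Big)\le\big(\tfrac14+o(1)\big)r^2.
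\]
A component with index $j$ is present only if $j\in S$, and it contributes at most $(2+o(1))r^2$. But in that case $\vartheta>2r$, so $z(x)\le1-2r^2+o(r^2)$. In all cases
\[
w(x)\le1+\big(\tfrac14+o(1)\big)r^2.
\]
Hence $\Phi(w)=0$ outside $E_2$, and therefore $h=\mathcal Th=N(w)$.

\medskip\noindent\emph{Step 3. The cutoff is inactive.}
By \eqref{Bbound} and \eqref{Mh}, $B[h,h]=O(r^3)$. Since $w\le1+O(r^2)$, we also have $\NN(w)=O(r^3+\beta r^2)=O(r^3)$. Consider the largest interval containing $0$ on which $|\rho-1|\le r^{5/2}$. On it, Lemma \ref{energy} with $g=0$ gives $\rho^2=1+O(r^3)$. For small $r$ this interval is therefore all of $\R$. By Lemma \ref{equiv}, $\LL w=N(w)$.

Finally, $w=\cos\theta+O(r^2)$ and $w\ge-1-O(r^{5/2})$. Together with Step 2, this verifies Definition \ref{def} with $x_j=\theta^{-1}(2\pi j)$, $d=2\pi$ and
\[
(b_1,b_2,b_3,b_4)=\big(\tfrac12,\ \tfrac34,\ 1+\tfrac3{10}r^2,\ 1+\tfrac4{10}r^2\big).
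\]
The proposition is proved. \qed

\section{Chaotic Solutions for Pure Powers}\label{S4}
Let $\sigma<1/2$ and $a=\frac12-\sigma$, so that $p_*+1=1/a$. Put
\[
(\varsigma,\nu):=\begin{cases}(-1,\ p_*-1)&\mbox{in case (L) with }\sigma<1/6,\\(1,\ 1)&\mbox{otherwise,}\end{cases}
\qquad\qquad p:=p_*+\varsigma\tau^{-\nu}.
\]
In this section $N(w):=|1+w|^p-1-pw$, which is nonnegative by convexity.

\begin{prop}\label{bubble}
For all sufficiently large $\tau$, the equation $\LL w=N(w)$ has a chaotic family of solutions with $w_S\ge-1/2$.
\end{prop}

By \eqref{power}, this proves Theorem \ref{thm2}. It also proves Theorem \ref{thm3}(ii), because $\frac{n+2\sigma+2\alpha}{n-2\sigma}=p_*$ exactly when $\alpha=\frac{2\sigma(n-1)}{1-2\sigma}$.

We shall fix a small constant $\delta$ and large constants $L$ and $K$, in this order, and then take $\tau$ large. Constants denoted by $C$ or implied by $\asymp$ are independent of $\delta,L,K$. Constants implied by $O$ may depend on $L$ but, until the proof of Lemma \ref{L3}, not on $K$. The symbol $o$ refers to $\tau\to\infty$. All estimates are uniform in $S$, in the index $j$ and in the unknowns.

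\subsection{The Construction}
Write $\jy=(1+y^2)^{1/2}$. Let $U={\rm const}\cdot\jy^{-2a}$ be the bubble, normalized by $U=R*U^{p_*}$. D\'avila-del Pino-Sire \cite{DPS} proved that the bounded solutions of $(-\Delta)^\sigma\phi=p_*U^{p_*-1}\phi$ are the linear combinations of
\[
Z_1:=U',\qquad Z_2:=aU+yU'.
\]
Fix $Y=(Y_1,Y_2)$ with $Y_k\in C_c^\infty(-1,1)$ and $\int Y_kZ_l=\delta_{kl}$. Fix $\mu$ with $\max\{7a/4,1/p_*\}<\mu<2a$, and let
\[
X:=\big\{\phi\in C(\R):\|\phi\|:=\sup\jy^\mu|\phi|<\infty\big\},\qquad X_0:=\Big\{\phi\in X:\int\phi Y=0\Big\}.
\]
For $\gamma>1$ we have $R*\jy^{-\gamma}\le C\jy^{-2a}$. So convolution with $R$ sends the functions bounded by $\jy^{-\gamma}$ into a compact subset of $X$. It follows that
\[
\mathcal A:X_0\times\R^2\to X,\qquad\mathcal A(\phi,q):=\phi-R*\big(p_*U^{p_*-1}\phi+q\cdot Y\big),
\]
is Fredholm of index zero. If $\mathcal A(\phi,q)=0$, integration against $U^{p_*-1}Z_l$ gives $q=0$. Then $\phi$ is a combination of $Z_1,Z_2$ lying in $X_0$, so $\phi=0$. Thus $\mathcal A$ is an isomorphism.

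Fix $S\subset\Z$ and put $A:=K/\tau$. Our unknowns are:
\begin{itemize}
\item a function $\bar w\in C(\R)$ with $|\bar w|\le4A$;
\item for $j\in\Z$, a shift $t_j\in[-1,1]$;
\item for $j\in S$, a height $T_j\in[\tau/L,L\tau]$ and a pair $(\phi_j,q_j)\in X_0\times\R^2$ with $\|\phi_j\|+|q_j|\le\delta$.
\end{itemize}
We use the product topology, with locally uniform convergence for $\bar w$. The unknowns then form a closed convex subset $\mathcal K$ of a Fr\'echet space.

Define
\[
x_0:=t_0,\qquad x_j:=x_{j-1}+2\pi+t_j\ \ (j>0),\qquad x_j:=x_{j+1}-2\pi+t_j\ \ (j<0).
\]
For $j\in S$ define $\lda_j$ by $\lda_j^{2\sigma}=c_pT_j^{1-p}$. Since $\tau^{p-p_*}\to1$,
\be\label{scales}
\lda_j\asymp T_j^{-1/a},\qquad T_j^p\lda_j\asymp T_j\lda_j^{2a}\asymp T_j^{-1}.
\ee
Choose $\eta\in C_c^\infty(-1,1)$ with $0\le\eta\le1$ and $\eta=1$ on $[-\frac12,\frac12]$. For $j\in S$ let $\eta_j:=\eta(\cdot-x_j)$ and
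\[
D_j(x_j+\lda_jy):=T_j\,(U+\phi_j)(y),\qquad g_j(x_j+\lda_jy):=T_j^p\,q_j\cdot Y(y).
\]
Then set
\[
w:=\bar w+\sum_{j\in S}\eta_jD_j,\qquad h:=N(w)+\sum_{j\in S}g_j,
\]
\[
h_j:=\eta_jh,\qquad\tilde h_j(y):=T_j^{-p}h_j(x_j+\lda_jy)\qquad(j\in S).
\]
For $j\notin S$ we put $h_j:=0$. We call the intervals $|x-x_j|\le1/4$, $j\in S$, the \emph{cores}.

Let $\zeta$ solve \eqref{osc} with $\zeta(0)=A$, where $\chi=1$ on $[0,2A]$ and $\chi=0$ on $[3A,\infty)$. Then $|\zeta|\le3A$. Put $F_j:=\im\zeta(x_j)$ for $j\notin S$, and
\[
F_j:=-\int g_jw',\qquad G_j:=-\int g_j\big(aw+(x-x_j)w'\big)\qquad\mbox{for }j\in S.
\]
In these integrals the derivative is understood to be moved off $w$ by parts. Define a map $\mathcal T$ on $\mathcal K$ by
\begin{align*}
\bar w&\mapsto z+M*h-\sum_{j\in S}\eta_j\,(M*h_j),\\
(\phi_j,q_j)&\mapsto\mathcal A^{-1}\Big(M_{\lda_j}*\tilde h_j-R*\big(U^{p_*}+p_*U^{p_*-1}\phi_j+q_j\cdot Y\big)\Big),\\
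t_j&\mapsto\Pi(t_j-F_j),\qquad\qquad T_j\mapsto\Pi(T_j-\varsigma G_j),
\end{align*}
where $\Pi$ denotes the nearest point of the admissible interval. The proposition rests on three lemmas.

\begin{lem}\label{L1}
There is $\gamma>1$ such that, everywhere on $\mathcal K$,
\be\label{hest}
0\le\tilde h_j\le C\jy^{-\gamma},\qquad\tilde h_j\ge1/C\ \mbox{ on }[-1,1],\qquad0\le h\le C\tau^{-3/2}\ \mbox{ off the cores}.
\ee
The map $\mathcal T$ has a fixed point, and at this point
\be\label{fix}
D_j=M*h_j,\qquad w=z+M*h,\qquad\bar w=z+O(1/\tau).
\ee
\end{lem}

\begin{lem}\label{L2}
At the fixed point, $|\zeta|\le2A$ on $\R$. Moreover $F_j=0$ and $\zeta(x_j)=A+O(1/\tau)$ for all $j\in\Z$.
\end{lem}

\begin{lem}\label{L3}
At the fixed point, $G_j=0$ for all $j\in S$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{bubble}]
For $j\in S$, the function $V(y):=T_j^{-1}w(x_j+\lda_jy)$ satisfies $|V-U|\le2\delta$ on $[-1,1]$. The equations $F_j=G_j=0$ read
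\[
q_j\cdot\int YV'=0,\qquad q_j\cdot\int Y(aV+yV')=0.
\]
After an integration by parts, the matrix of this system is seen to be within $C\delta$ of the identity. So $q_j=0$ and $h=N(w)$. Since $\chi(|\zeta|)\equiv1$, Lemma \ref{equiv} gives $\LL w=N(w)$. Also $w\ge z\ge-2A$.

By \eqref{osc}, \eqref{scales} and \eqref{hest},
\be\label{free}
\zeta(x)=e^{i(x-x')}\zeta(x')+O(1/\tau)\qquad\mbox{for }|x-x'|\le20.
\ee
Recall that $1/\tau=A/K$. Lemma \ref{L2} thus gives $t_j=O(1/K)$ and
\[
\bar w(x)=A\big(\cos(x-x_j)+O(1/K)\big)\qquad\mbox{for }|x-x_j|\le4.
\]
We have $w=\bar w$ except within distance $1$ of the points $x_j$, $j\in S$, and at these points $w(x_j)\asymp T_j$. So Definition \ref{def} holds with $d=2\pi$ and $(b_1,b_2,b_3,b_4)=(\frac12A,\frac34A,2A,3A)$.
\end{proof}

\subsection{Proof of Lemma \ref{L1}}
Let $j\in S$ and $x=x_j+\lda_jy$ with $|x-x_j|\le1$. By \eqref{scales} and $\mu<2a$, for large $\tau$ we have
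\[
|w(x)|\le CT_j\jy^{-\mu},\qquad T_j^{-1}\le C\jy^{-a}.
\]
Now $N(w)\le C|w|^p$ if $p\le2$, and $N(w)\le C(|w|^p+w^2)$ if $p>2$. Hence
\[
|\tilde h_j|\le C\jy^{-\mu p}+C\jy^{-2\mu-a(p-2)}.
\]
Since $\mu p_*>1$ and $2\mu+a(p_*-2)=1+2\mu-3a>1$, we obtain $|\tilde h_j|\le C\jy^{-\gamma}$ with a fixed $\gamma\in(1,\mu p_*)$. Moreover,
\be\label{conv}
\tilde h_j-|U+\phi_j|^{p_*}-q_j\cdot Y\to0\quad\mbox{locally uniformly as }\tau\to\infty.
\ee
For small $\delta$ this gives $\tilde h_j\ge1/C$ on $[-1,1]$. Since $N\ge0$ and $Y$ is supported in $[-1,1]$, it follows that $h\ge0$. Off the cores, $|w|\le4A+O(\tau^{1-\mu/a})\le\tau^{-3/4}$, so $h\le C\tau^{-3/2}$. This proves \eqref{hest}. In particular $\int h_j\asymp T_j^{-1}$, and \eqref{free} holds on all of $\mathcal K$.

We check that $\mathcal T(\mathcal K)\subset\mathcal K$. In the new $\bar w$, the part of $h$ off the cores contributes $O(\tau^{-3/2})$. The $j$-th core contributes nothing where $|x-x_j|\le1/2$, and at most $O(1/\tau)M(|x-x_j|/2)$ elsewhere. So the new $\bar w$ equals $z+O(1/\tau)$, and it is bounded by $4A$ if $K$ is large.

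Next, \eqref{conv}, \eqref{hest} and Lemma \ref{kernel}(ii) show that
\[
M_{\lda_j}*\tilde h_j-R*\big(|U+\phi_j|^{p_*}+q_j\cdot Y\big)
\]
tends to $0$ uniformly. It is also bounded by $C\jy^{-2a}$, so it tends to $0$ in $X$. Furthermore,
\[
\big||U+\phi_j|^{p_*}-U^{p_*}-p_*U^{p_*-1}\phi_j\big|\le C\delta^{\min\{2,p_*\}}\jy^{-\mu p_*}.
\]
The new $(\phi_j,q_j)$ therefore has norm at most $C\delta^{\min\{2,p_*\}}+o(1)\le\delta$.

For fixed $\tau$, the function $h$ is uniformly bounded and depends continuously on the unknowns in the locally uniform topology. So $\mathcal T$ is continuous, by \eqref{hest} and dominated convergence. The new functions $\bar w$ are equicontinuous. The arguments of $\mathcal A^{-1}$ are equicontinuous and bounded by $C\jy^{-2a}$. Hence $\mathcal T(\mathcal K)$ is relatively compact, and the Schauder-Tychonoff theorem gives a fixed point.

At the fixed point $U+\phi_j=M_{\lda_j}*\tilde h_j$. By the choice of $\lda_j$ this means $D_j=M*h_j$, and the rest of \eqref{fix} follows. \qed

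\subsection{Proof of Lemma \ref{L2}}
Let $H$ be as in Lemma \ref{energy}, with $g=\sum g_j$. Split $h$ into its restrictions to the cores and a remainder bounded by $C\tau^{-3/2}$. Pairs of distinct cores contribute $O(\tau^{-2})$ to $B[h,h]$, because $\sum_{k\ge1}(k+1)|M'(k)|\le C$. Terms containing the remainder are estimated by \eqref{Bbound}. Thus, for every $j\in\Z$,
\be\label{Bloc}
B[h,h](t)=B[h_j,h_j](t)+O(\tau^{-2})+O(\tau^{-3/2})(M*h)(t)\qquad\mbox{for }|t-x_j|\le2.
\ee
At $t=x_j\pm2$ we have $B[h_j,h_j]=0$, $M*h=O(1/\tau)$ and $|\NN(w)|\le CA^3=o(\tau^{-2})$. Hence
\be\label{Hend}
H(x_j\pm2)=\frac{|\zeta(x_j\pm2)|^2}{2\kappa}+O(\tau^{-2}).
\ee

We prove by induction on $j\ge0$ that $F_j=0$ and $|\zeta(x_j)-A|\le A/10$. Use \eqref{free} together with the induction hypothesis, or with $\zeta(0)=A$ if $j=0$. For large $K$ this gives $|\zeta|\le2A$ on $[x_0-2,x_j+2]$, and
\be\label{phase}
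|\zeta(x_j)-Ae^{it_j}|\le A/5.
\ee

Suppose that $j\in S$. Lemma \ref{energy} gives $F_j=H(x_j+2)-H(x_j-2)$, while $(|\zeta|^2)'=2\kappa h\im\zeta$. By \eqref{hest}, $\int h_j|x-x_j|\,dx=o(1/\tau)$. So \eqref{Hend} and \eqref{free} yield
\[
F_j=\int_{x_j-2}^{x_j+2}h\im\zeta+O(\tau^{-2})=\Big(\int h_j\Big)\big(\im\zeta(x_j)+O(1/\tau)\big).
\]
Thus, whether or not $j\in S$, the number $F_j$ is a positive multiple of $\im\zeta(x_j)+O(A/K)$.

By \eqref{phase}, $F_j>0$ if $t_j=1$, and $F_j<0$ if $t_j=-1$. The equation $t_j=\Pi(t_j-F_j)$ therefore forces $F_j=0$. Consequently $\im\zeta(x_j)=O(1/\tau)$, and $\re\zeta(x_j)>0$ by \eqref{phase}.

Since $F_0=\dots=F_j=0$, Lemma \ref{energy} gives $H(x_j+2)=H(x_0-2)$ exactly. By \eqref{Hend} and \eqref{free}, $|\zeta(x_j)|=A+O(1/\tau)$, with a constant independent of $j$. Hence $\zeta(x_j)=A+O(1/\tau)$, which closes the induction when $K$ is large. The same induction applies to $j\le0$. \qed

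\subsection{Proof of Lemma \ref{L3}}
Fix $j\in S$ and translate so that $x_j=0$. From now on, constants implied by $O$ may depend on $K$. By \eqref{hest} and \eqref{fix},
\be\label{Dj}
0\le D_j\le CT_j\langle x/\lda_j\rangle^{-2a}\le O(1/\tau)|x|^{-2a},\qquad\int_\R D_j=O(1/\tau),
\ee
and $w-D_j=O(1/\tau)$ on $[-2,2]$.

We derive a Pohozaev identity by integrating $H$. On the one hand, Lemma \ref{energy} and \eqref{Hend} give
\[
\int_{-2}^2H=2H(2)+2H(-2)-\int_{-2}^2xH'=\int xg_jw'+O(\tau^{-2}).
\]
On the other hand, \eqref{Bloc} and \eqref{xM} give
\begin{align*}
\int_{-2}^2B[h,h]&=\frac12\iint(x-y)M'(x-y)h_j(x)h_j(y)\,dx\,dy+O(\tau^{-2})\\
&=-a\int h_jD_j+\sigma(p-e_0)\int D_j^2+O(\tau^{-2})\\
&=\int_{-2}^2\big(-a(N(w)+g_j)w+\sigma(p-e_0)w^2\big)+O(\tau^{-2}).
\end{align*}
Since $|\zeta|^2=O(\tau^{-2})$, we conclude that
\[
G_j=\int_{-2}^2Q(w)+O(\tau^{-2}),\qquad Q(w):=awN(w)-\NN(w)-\sigma(p-e_0)w^2.
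\]

For $|w|\le1$ we have $|Q(w)|\le Cw^2$. For $w\ge1$, with $v:=1+w$,
\[
Q(w)=\Big(a-\frac1{p+1}\Big)v^{p+1}-av^p+\sigma e_0v^2+O(v).
\]
By \eqref{Dj} and dominated convergence, $\int_{-2}^2\min\{|w|,w^2\}=o(1/\tau)$. Also $w\ge z\ge-2A$. So, with $E:=\{|x|\le2:w\ge1\}$,
\be\label{Poh}
G_j=\frac{p-p_*}{(p+1)(p_*+1)}\int_Ev^{p+1}-P_j+o(1/\tau),\qquad P_j:=\int_E\big(av^p-\sigma e_0v^2\big).
\ee
The set $E$ contains $[-\lda_j,\lda_j]$, where $v\asymp T_j$, and $v\le3D_j$ on $E$. By \eqref{Dj} and \eqref{scales},
\[
\int_Ev^{p+1}\asymp1,\qquad\int_Ev^p\asymp T_j^{-1}.
\]

We claim that $\varsigma P_j\asymp T_j^{-\nu}$. In case (C) this is clear, since $e_0=0$. In case (L) there are three possibilities.
\begin{itemize}
\item If $\sigma<1/6$, then $p_*<2$ and $4a>1$. So $\int_Ev^2\asymp T_j^2\lda_j\asymp T_j^{1-p_*}$, which dominates $\int_Ev^p$.
\item If $\sigma=1/6$, then $p_*=2$ and $v^{p-2}\to1$ uniformly on $E$. The claim follows from $a=1/3>\sigma$.
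\item If $\sigma>1/6$, then $p_*>2$. H\"older's inequality and $\int_Ev=o(1/\tau)$ give $\int_Ev^2=o(1/\tau)$.
\end{itemize}
Thus \eqref{Poh} reads
\[
\varsigma G_j=k_1\tau^{-\nu}-k_2T_j^{-\nu}+o(\tau^{-\nu}),\qquad 1/C\le k_1,k_2\le C,
\]
with $C$ independent of $L$ and $K$. Choose $L$ with $L^\nu>2C^2$. Then, for large $\tau$, $\varsigma G_j>0$ if $T_j=L\tau$, and $\varsigma G_j<0$ if $T_j=\tau/L$. The equation $T_j=\Pi(T_j-\varsigma G_j)$ forces $G_j=0$. \qed

\section{Proof of Theorem \ref{thm4}}\label{S5}
After rescaling as in Section \ref{S3}, we have a bounded solution of $\LL w=N(w)$, in case (L) with $p=2$. Here $N(0)=0$ and $N$ has Lipschitz constant at most $\delta$; we extend $N$ to $\R$ with the same constant. Put $h=N(w)$, $z=w-M*h$ and $\zeta=z-iz'$. By Lemma \ref{equiv}, $z''+z=-\kappa h$. So $\zeta$ is bounded and solves \eqref{osc} with $\chi\equiv1$.

For small $\delta$ we have $\|w\|_\infty\le2\|\zeta\|_\infty$. We may assume $w\not\equiv0$. Multiplying $w$ by a constant does not affect the hypotheses on $N$, so we may also assume $\|\zeta\|_\infty=1$. By Lemma \ref{energy}, $H$ is constant, and $|\NN(w)|+|B[h,h]|\le C\delta$. Hence $|\rho-1|+|\theta'-1|\le C\delta$ on $\R$.

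We take $\theta$ as the independent variable, and regard $w$, $\rho$ and $\omega:=dx/d\theta$ as functions of $\theta$. With $\hat h:=N(w)\omega$, they satisfy
\be\label{sys}
\begin{cases}
\displaystyle\omega=\big(1+\kappa\rho^{-1}N(w)\cos\theta\big)^{-1},\\[2mm]
\displaystyle w=\rho\cos\theta+\int_\R M\Big(\int_{\theta_1}^\theta\omega\Big)\hat h(\theta_1)\,d\theta_1,\\[3mm]
\displaystyle\frac{\rho^2}{2\kappa}=H-\NN(w)-\iint_{\theta_1<\theta<\theta_2}M'\Big(\int_{\theta_1}^{\theta_2}\omega\Big)\hat h(\theta_1)\hat h(\theta_2)\,d\theta_1d\theta_2.
\end{cases}
\ee

Let $(\tilde w,\tilde\rho,\tilde\omega)$ be another solution of \eqref{sys} with the same $H$ and the same bounds, and put
\[
\Delta:=\|w-\tilde w\|_\infty+\|\rho-\tilde\rho\|_\infty+\|\omega-\tilde\omega\|_\infty.
\]
Over an interval of length $t$, the integrals of $\omega$ and $\tilde\omega$ are both at least $t/2$ and differ by at most $t\Delta$. So the corresponding values of $M$ differ by at most $t|M'(t/2)|\Delta$, and those of $M'$ by at most $tM''(t/2)\Delta$.

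Recall that $M$, $t|M'|$ and $t^2M''$ are integrable. The first and third equations therefore give
\[
\|\omega-\tilde\omega\|_\infty+\|\rho-\tilde\rho\|_\infty\le C\delta\Delta.
\]
The second gives $\|w-\tilde w\|_\infty\le\|\rho-\tilde\rho\|_\infty+C\delta\Delta$. Hence $\Delta=0$ if $\delta$ is small.

The system \eqref{sys} is invariant under $\theta\mapsto\theta+2\pi$ and under $\theta\mapsto-\theta$. So $w$ and $\omega$ are even, $2\pi$-periodic functions of $\theta$. As a function of $x$, therefore, $w$ has period $\int_0^{2\pi}\omega$ and is even about the point where $\theta=0$. \qed

\section{Appendix}\label{S6}
We use the following characterization of Stieltjes functions.

\begin{prop}\label{St}{\rm\cite[Chapter 7]{SSV}}
Let $G$ be holomorphic in $\mathbb C\setminus(-\infty,0]$ and nonnegative on $(0,\infty)$, with $\im G\le0$ in the upper half-plane and $G(+\infty)=0$. Then $G(s)=\int_{[0,\infty)}(s+t^2)^{-1}\varrho_0(dt)$ for a positive measure $\varrho_0$.
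\end{prop}

\begin{proof}[Proof of Lemma \ref{kernel}]
Write $\ell(\xi)=\psi(\xi^2)$. The function $\psi$ maps the upper half-plane into itself. This is clear in case (L). In case (C), the argument of the $j$-th factor of \eqref{prod} is the angle subtended at $\xi^2$ by the interval $[-(m+2\sigma+2j)^2,-(m+2j)^2]$. These intervals are disjoint, so the sum of the angles lies in $(0,\pi)$.

Hence $-1/\psi$ also maps the upper half-plane into itself. Its only singularity off $(-\infty,0]$ is a simple pole at $1$, which is an atom of its Nevanlinna measure. Put $\kappa:=1/\psi'(1)>0$. Removing this atom, we see that
\[
G(s):=\frac1{\psi(s)}-\frac{\kappa}{s-1}
\]
has $\im G\le0$ in the upper half-plane. So $G$ is nonincreasing on $(0,\infty)$. It tends to $0$ at $+\infty$, and Proposition \ref{St} applies.

We have $G(0+)=\kappa-\frac1{p-1}<\infty$, so $\int t^{-2}\varrho_0(dt)<\infty$. Also $\varrho_0\ne0$, by \eqref{stir} and $\sigma<1$. Now \eqref{split} holds with $\varrho(dt):=\varrho_0(dt)/2t$, and $\|M\|_{L^1}=G(0+)$. The quantities $\xi_0$, $\kappa$ and $c_p$ are continuous in $p$, which gives the asserted uniformity in what follows.

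(i) Since $e^y-1\ge y^2/2$,
\[
\Sigma=\int\frac{2\,\varrho(dt)}{e^{2\pi t}-1}\le\frac1{\pi^2}\int t^{-2}\varrho(dt).
\]
It suffices to show that the last integral is at most $\int\varrho(dt)=M(0)$. In case (L), Stieltjes inversion gives
\[
\varrho(dt)=\frac{\sin\pi\sigma}{\pi(p-1)}\,\frac{dt}{t^{2\sigma}+t^{-2\sigma}-2\cos\pi\sigma},
\]
and the substitution $t\mapsto1/t$ shows that the two integrals are equal.

In case (C) we have $pm=m+2\sigma$. The first factor of \eqref{prod} alone gives $\Theta(pm)\ge(1+p^2)/2>p$, so $\xi_0<m+2\sigma$. Hence $\psi$ is holomorphic near $[-1,0]$, and it is increasing and negative there. It follows that $G$ is holomorphic near $[-1,0]$. So $\varrho$ is supported in $[1,\infty)$, and the inequality follows.

(ii) By \eqref{split} and \eqref{stir}, $\widehat M(\xi)\le C|\xi|^{-2\sigma}$. Therefore
\[
\varrho([t,2t])\le Ct\widehat M(t)\le Ct^{2a},
\]
and summing over dyadic intervals gives $M\le C|x|^{-2a}$. The transforms $\widehat{M_\lda}(\xi)=c_p\lda^{-2\sigma}\widehat M(\xi/\lda)$ are bounded by $C|\xi|^{-2\sigma}$ and converge to $|\xi|^{-2\sigma}$. So $M_\lda\to R$ as distributions. By monotonicity the convergence is pointwise away from $0$, and by domination it holds in $L^1_{\rm loc}$.

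Finally, the function inside the absolute value in \eqref{xM} is integrable. Its Fourier transform
\[
-\xi\widehat M'-2\sigma\widehat M-2\sigma(p-e_0)\widehat M^2
\]
is therefore bounded. By \eqref{stir}, $\xi\ell'=2\sigma(\ell+p-e_0)+O(|\xi|^{2\sigma-2})$. Together with \eqref{split}, this shows that the transform is $O(\xi^{-2})$ at infinity. It is thus integrable, and \eqref{xM} follows.
\end{proof}

\end{document}
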